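\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\1}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\Tr}{\operatorname{Tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem 3.4}
\newtheorem*{maincor}{Corollary 3.5}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[VOAs generated by rational subalgebras]{Rationality of unitary vertex operator algebras generated by Ising vectors\\ or by rational subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a simple unitary vertex operator algebra. We prove that every family of strongly rational unitary subalgebras of $V$ generates a strongly rational subalgebra. In particular, if $V_1=0$, then every set of Ising vectors in $V$ generates a rational and $C_2$-cofinite vertex operator algebra.
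\end{abstract}
\maketitle

\section*{Introduction}

An Ising vector in a vertex operator algebra (VOA) generates a copy of the Virasoro VOA $L(1/2,0)$ and defines an involution (\cite{Mi1}). In the positive-definite setting with zero weight one space, Sakuma \cite{Sa} determined the Griess algebras generated by two Ising vectors. Shimakura \cite{Sh} showed that all Ising vectors of $V_L^+$, for an even lattice $L$ without roots, come from sublattices $\sqrt2A_1$ and $\sqrt2E_8$. Together with the moonshine VOA, this gives a large supply of configurations of Ising vectors.

Much less is known about the VOAs which these configurations generate. The basic question is whether they are rational and $C_2$-cofinite, since then their modules form a modular tensor category (\cite{Hu}). This holds for framed VOAs (\cite{DGH}). Other cases have been approached by identifying the VOA explicitly, for instance for two Ising vectors (\cite{LYY}) and for Ising vectors of $\sigma$-type (\cite{JLY}). The difficulty in general is that a generating set need not generate $V/C_2(V)$, so nilpotency of the generators in $V/C_2(V)$ says little.

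We answer the question for unitary VOAs, and we allow arbitrary strongly rational subalgebras in place of $L(1/2,0)$.

\begin{mainthm}
Let $V$ be a simple unitary VOA and $\{U^i\}_{i\in I}$ any family of strongly rational unitary subalgebras of $V$. Then the subalgebra generated by the $U^i$ is strongly rational.
\end{mainthm}

\begin{maincor}
Let $V$ be a simple unitary VOA and $E$ a set of Ising vectors in $V$. Assume that $V_1=0$ or that the elements of $E$ are real. Then $E$ generates a strongly rational VOA.
\end{maincor}

Nothing is assumed about the relative position of the $U^i$, and $V$ need not be rational. Hence every simple unitary VOA has a largest strongly rational unitary subalgebra (Corollary \ref{core}). The theorem fails without unitarity, even for simple self-dual VOAs of CFT type (Example \ref{counter}).

The closest earlier result is the criterion used by Dong, Jiao and Xu \cite{DJX} for the Haagerup VOAs. It starts from an expression of the conformal vector as a linear combination of conformal vectors of regular unitary subalgebras. Generators need not provide such an expression. Already in the $3A$-algebra of \cite{LYY}, the conformal vector is not in the span of the Ising vectors.

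The main idea is to replace nilpotency by a boundedness property which is inherited by all products. Let $K_p$ be the orthogonal complement of the $p$-th term of Li's filtration \cite{Li}, so that $K_1=C_2(V)^\perp$. We call a vector \emph{tame} if each of its modes is bounded on each $K_p$. Tame vectors form a vertex subalgebra (Lemma \ref{key}), which contains every $C_2$-cofinite unitary subalgebra. If the conformal vector is tame, then $L_0$ is bounded on $K_1$, and $V$ is $C_2$-cofinite.

For rationality, we use the natural cone of a von Neumann algebra to prove reflection positivity of two-point functions on a rectangular torus. This excludes pseudo-traces from the $S$-transform of the vacuum character, and results of McRae \cite{Mc} complete the proof. The von Neumann algebra comes from \cite{CKLW} in the case of Ising vectors, and from the energy bounds of \cite{OA} together with \cite{CTW} in general.

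\section{Preliminaries}

\subsection{Unitary VOAs and their subalgebras}
A VOA is \emph{strongly rational} if it is simple, self-dual, of CFT type, $C_2$-cofinite and rational. We write $Y(a,z)=\sum a_{(n)}z^{-n-1}$. For $a\in V_d$ we put $a_n=a_{(n+d-1)}$ and $o(a)=a_0$, and we extend this notation linearly. The conformal vector is $\omega$ and the central charge is $c$.

For unitary VOAs we follow \cite[Section 5]{CKLW}. From now on \emph{all unitary VOAs are simple}, hence self-dual and of CFT type. A unitary VOA has an inner product $(\cdot|\cdot)$, linear in the second variable, and an antilinear involutive automorphism $\theta$ such that
\begin{equation}\label{adj}
(a_nu|v)=(u|(a^*)_{-n}v),\qquad a^*=e^{L_1}(-1)^{L_0}\theta a .
\end{equation}
A vector $a$ is \emph{real} if $\theta a=a$, and \emph{Hermitian} if $a^*=a$.

A \emph{unitary subalgebra} is a vertex subalgebra $U$ stable under $\theta$, $L_0$ and $L_1$. It is a unitary VOA with its own conformal vector $\omega^U$, and $L_n^U=L_n$ on $U$ for $n\ge-1$. The operators $L_0^U$ and $L_0-L_0^U$ on $V$ commute and are nonnegative. Any family of unitary subalgebras generates a unitary subalgebra, and so does any set of real quasi-primary vectors.

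\begin{lemma}\label{dec}
Let $U$ be a $C_2$-cofinite unitary subalgebra of a unitary VOA $V$. Then $V$ is an orthogonal direct sum of irreducible ordinary $U$-modules. Up to isometric isomorphism, only finitely many modules occur.
\end{lemma}

\begin{proof}
The weight grading makes $V$ an $\mathbb N$-graded $U$-module. By \eqref{adj}, the orthogonal complement of a graded submodule is a graded submodule.

Let $N\ne0$ be a graded submodule with lowest degree $m$. Choose a graded submodule $N'\subset N$ with $N'_m\neq0$ of least dimension. The submodule generated by $N'_m$ has no nontrivial orthogonal decomposition, so it is irreducible. Splitting off such submodules degree by degree exhausts $V$.

A $C_2$-cofinite VOA has only finitely many irreducible $\mathbb N$-graded modules, and they are ordinary (\cite{DLM}). By Schur's lemma, an invariant inner product on each of them is unique up to a scalar.
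\end{proof}

\subsection{Ising vectors}
An \emph{Ising vector} is an element $e\in V_2$ which generates a vertex subalgebra isomorphic to $L(1/2,0)$ and is its conformal vector. The VOA $L(1/2,0)$ is strongly rational.

\begin{lemma}\label{ising}
Let $e$ be an Ising vector in a unitary VOA $V$.
\begin{enumerate}
\item If $e$ is real, then it generates a unitary subalgebra.
\item If $V_1=0$, then $e$ is real.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $L_1e=0$. This is clear if $V_1=0$, and it is \cite[Lemma 4.3]{DO} in general. This gives (1).

Suppose $V_1=0$, and let $\langle a,b\rangle=(\theta a|b)$ be the invariant bilinear form. Both $e$ and $\theta e$ are Ising vectors, and $\langle e,e\rangle=1/4$. Their halves are primitive axes of the Griess algebra $V_2$ with the Ising fusion rules (\cite{Mi1}). Sakuma's theorem, in the form of \cite{HRS} which does not assume positivity, gives
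\[
\|e\|^2=\langle\theta e,e\rangle\in\left\{\tfrac14,\ \tfrac1{2^5},\ \tfrac{13}{2^{10}},\ \tfrac1{2^7},\ \tfrac3{2^9},\ \tfrac5{2^{10}},\ \tfrac1{2^8},\ 0\right\}.
\]
Hence $\|e-\theta e\|^2=2\|e\|^2-1/2\le0$.
\end{proof}

\subsection{Trace functions}\label{traces}
In this subsection $V$ is a $C_2$-cofinite unitary VOA. A \emph{module} is a grading-restricted generalized module $G=\bigoplus_{h\in\C}G_{[h]}$, where $G_{[h]}$ is a generalized eigenspace of $L_0$. Modules have finite length. Let $M^0=V,M^1,\dots,M^r$ be the irreducible ones.

We use Zhu's vertex operators $Y[a,z]=Y(e^{2\pi izL_0}a,e^{2\pi iz}-1)$. Their grading operator is $L[0]=L_0+\sum_{n\ge1}\frac{(-1)^{n-1}}{n(n+1)}L_n$. It commutes with $\theta$, and $(-1)^{L[0]}=e^{L_1}(-1)^{L_0}$. Thus
\begin{equation}\label{star}
a^*=(-1)^{L[0]}\theta a .
\end{equation}

A \emph{cyclic functional} on a module $G$ is a family $t=(t_h)$ of the following kind. Each $t_h$ is a linear functional on the algebra of operators on $G_{[h]}$ induced by polynomials in the modes which preserve weights. Moreover,
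\begin{equation}\label{cyc}
t_h(yx)=t_{h'}(xy)
\end{equation}
whenever $x$ and $y$ are polynomials in the modes which shift weights by $h'-h$ and $h-h'$, respectively. Traces, the pseudo-traces of \cite{Mi2}, and their linear combinations on direct sums are examples.

For $q=e^{2\pi i\tau}$ with $\operatorname{Im}\tau>0$, put
\begin{gather*}
\langle x\rangle_{t,\tau}=\sum_h t_h(x\,q^{L_0-c/24}),\qquad Z_t(v,\tau)=\langle o(v)\rangle_{t,\tau},\\
F_t(u,v;z,\tau)=\sum_{n\in\Z}e^{-2\pi inz}\langle u_nv_{-n}\rangle_{t,\tau}.
\end{gather*}
For the ordinary trace on $G$ we write $Z_G$ and $F_G$. Set
\[
(SZ_G)(v,\tau)=Z_G\big((-1/\tau)^{L[0]}v,-1/\tau\big).
\]

The following is due to Zhu \cite[Section 4]{Zh} and Miyamoto \cite[Sections 4 and 5]{Mi2}; see also \cite{GZ}. Zhu's proof of (1) and (2) uses only the property \eqref{cyc} of the trace.

\begin{proposition}\label{zhu}
Let $t$ be a cyclic functional and $u,v\in V$.
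\begin{enumerate}
\item The series $Z_t(v,\tau)$ and $\langle o(u)o(v)\rangle_{t,\tau}$ are finite sums of terms $q^\alpha(\log q)^kf(q)$, where $f$ is a power series converging for $|q|<1$.
\item The series $F_t(u,v;z,\tau)$ converges for $-\operatorname{Im}\tau<\operatorname{Im}z<0$. It extends to an elliptic function of $z$ with poles only in $\Z+\Z\tau$, whose Laurent series at $0$ is $Z_t(Y[u,z]v,\tau)$.
\item There is a cyclic functional $t'$ on some module such that $SZ_V=Z_{t'}$.
\end{enumerate}
\end{proposition}

The next statement is a consequence of McRae's work (cf.\ also \cite{WY}).

\begin{proposition}\label{mcrae}
If $SZ_V=\sum_js_jZ_{M^j}$ with $s_j\in\C$, then $V$ is rational.
\end{proposition}

\begin{proof}
By \cite[Main Theorem 2]{Mc}, the hypothesis implies that the module category is rigid, so it is a finite tensor category. The open Hopf link with $M^i$ is then a natural endomorphism of the identity functor. Let $\lambda_{ij}$ be the scalar by which it acts on $M^j$.

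By \cite[Section 5.1]{Mc}, $SZ_{M^i}$ is obtained by inserting this endomorphism into the traces which express $SZ_V$. That is,
\[
SZ_{M^i}=\sum_js_j\lambda_{ij}Z_{M^j}.
\]
The functions $Z_{M^j}$ are linearly independent and $S$ is injective. Hence the matrix $(\lambda_{ij})$ is invertible, and in particular its columns are distinct. For $j\ne k$, an extension of $M^j$ by $M^k$ is therefore split by the eigenspaces of some open Hopf link.

Also $\operatorname{Ext}^1(V,V)=0$ by \cite[Theorem 4.4.1]{EGNO}. Thus the unit object $V$ is projective, and the category is semisimple by \cite[Corollary 4.2.13]{EGNO}. For a $C_2$-cofinite VOA this is equivalent to rationality.
\end{proof}

\subsection{Strong locality}\label{nets}
We recall some notions from \cite{CKLW}. Let $V$ be a unitary VOA with Hilbert completion $\mathcal H$. It is \emph{energy-bounded} if, for each $a\in V$, the norm of $a_n|_{V_m}$ is bounded by a polynomial in $|n|$ and $m$. In that case, for a smooth function $f$ on $\mathbb R/\Z$, let $Y(a,f)$ be the closure of $\sum_n\hat f_na_n$, where $\hat f_n=\int_0^1 f(x)e^{-2\pi inx}dx$.

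For each interval, the operators $Y(a,f)$ with $f$ supported in it generate a von Neumann algebra. The VOA is \emph{strongly local} if it is energy-bounded and the algebras of disjoint intervals commute.

Suppose that $V$ is strongly local, and let $\M$ be the algebra of the interval $(0,1/2)$. We need two facts (\cite[Sections 3 and 6, Theorem B.4]{CKLW}).
\begin{enumerate}
\item[(N1)] The vacuum $\1$ is cyclic and separating for $\M$, and its modular conjugation is $\theta$.
\item[(N2)] The closures $P_\pm$ of $L_0\pm\frac12(L_1+L_{-1})$ are nonnegative, self-adjoint and annihilate $\1$. Moreover, $e^{\pm isP_\pm}\M e^{\mp isP_\pm}\subset\M$ for $s\ge0$.
\end{enumerate}
The operators $P_\pm$ generate the two parabolic M\"obius groups fixing an endpoint of the interval.

\begin{proposition}\label{local}
A unitary VOA $V$ generated by strongly rational unitary subalgebras is strongly local.
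\end{proposition}

\begin{proof}
If $V$ is generated by real Ising vectors, this is a case of \cite[Theorem 8.3]{CKLW}.

In general we use the criterion of \cite[Theorem 3.7]{CTW} and \cite[Theorem 8.1]{CKLW}, as in \cite[Section 3]{OA}. It says that $V$ is strongly local if it is generated by $\omega$, vectors of weight one, and Hermitian primary vectors $a$ of weights $d\ge2$ satisfying
\begin{equation}\label{opt}
\|a_0\xi\|\le C_a\|(1+L_0)^{d-1}\xi\|\qquad(\xi\in V).
\end{equation}

Let $U\ne\C\1$ be one of the given subalgebras, with central charge $c_U$. By \cite[Theorem 3.1]{OA}, every Hermitian quasi-primary $a\in U_d$ with $d\ge2$ satisfies \eqref{opt} on each ordinary unitary $U$-module, with $L_0^U$ in place of $L_0$. The operators $L_0^U$ and $L_0-L_0^U$ commute and are nonnegative. By Lemma \ref{dec}, $a$ therefore satisfies \eqref{opt} on $V$.

Now $U$ is generated by $\omega^U$ and its Hermitian primary vectors, and the latter are primary in $V$. The vector $\omega^U-(c_U/c)\omega$ is Hermitian and primary of weight $2$, and it satisfies \eqref{opt}. Hence the criterion applies.
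\end{proof}

\section{$C_2$-cofiniteness of the generated VOA}

Let $V$ be a unitary VOA. For $p\in\Z$, let $F^p$ be the span of the vectors
\[
a^1_{(-1-k_1)}\cdots a^m_{(-1-k_m)}b\qquad(a^i,b\in V,\ k_i\ge0,\ k_1+\dots+k_m\ge p).
\]
These graded subspaces decrease with $p$. By \cite[Sections 2 and 3]{Li},
\begin{equation}\label{li}
F^p=V\ \ (p\le0),\qquad F^1=C_2(V),\qquad a_{(n)}F^p\subset F^{p-n-1}\ \ (a\in V,\ n\in\Z).
\end{equation}
Let $K_p$ be the orthogonal complement of $F^p$ in $V$. The $K_p$ are graded and increase with $p$. We have $V=K_p\oplus F^p$, and $K_p=0$ for $p\le0$.

\begin{lemma}\label{shift}
Let $a\in V_0\oplus\dots\oplus V_d$. Then $a_{(n)}K_p\subset K_{p+2d-n-1}$. In particular, $a_{(n)}K_p=0$ for $n\ge p+2d-1$.
\end{lemma}

\begin{proof}
We may assume $a\in V_d$. By \eqref{adj}, the adjoint of $a_{(n)}$ is a linear combination of the operators $(L_1^j\theta a)_{(2d-n-2-j)}$ with $j\ge0$. By \eqref{li}, these map $F^{p+2d-n-1}$ into $F^{p+j}\subset F^p$.
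\end{proof}

\begin{definition}
A vector $a\in V$ is \emph{tame} if the restriction of $a_{(n)}$ to $K_p$ is a bounded operator for all $n,p\in\Z$. The bound may depend on $a$, $n$ and $p$.
\end{definition}

The vanishing in Lemma \ref{shift} holds on all of $K_p$ at once, although $K_p$ may contain vectors of arbitrarily large weight. This is what makes the next lemma work.

\begin{lemma}\label{key}
The tame vectors form a vertex subalgebra of $V$.
\end{lemma}

\begin{proof}
They form a subspace containing $\1$. Let $a$ and $b$ be tame, and let $k,n,p\in\Z$. The Borcherds identity gives
\[
(a_{(k)}b)_{(n)}=\sum_{j\ge0}(-1)^j\binom kj\Big(a_{(k-j)}b_{(n+j)}-(-1)^kb_{(k+n-j)}a_{(j)}\Big).
\]
By Lemma \ref{shift}, both $b_{(n+j)}$ and $a_{(j)}$ vanish on $K_p$ for large $j$. So on $K_p$ the right hand side is a fixed finite sum.

In each term, the factor applied first is bounded on $K_p$, and it maps $K_p$ into some $K_{p'}$ by Lemma \ref{shift}. The other factor is bounded on $K_{p'}$. Hence $a_{(k)}b$ is tame.
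\end{proof}

\begin{lemma}\label{tame}
Let $U$ be a $C_2$-cofinite unitary subalgebra of $V$. Then every vector of $U$ is tame in $V$.
\end{lemma}

\begin{proof}
Write $V=\bigoplus_\alpha N^\alpha$ as in Lemma \ref{dec}. Let $N^\alpha(k)$ be the $k$-th level of $N^\alpha$ above its lowest weight space. Fix $p\ge1$.

By Buhl's theorem \cite{Bu}, for every irreducible module $N$ of a $C_2$-cofinite VOA $U$ of CFT type, the graded subspace
\[
C_{p+1}(N)=\operatorname{Span}\{u_{(-p-1)}w\mid u\in U,\ w\in N\}
\]
has finite codimension. Only finitely many isomorphism types occur among the $N^\alpha$. Hence there is $\ell$, independent of $\alpha$, such that
\[
N^\alpha(k)\subset C_{p+1}(N^\alpha)\subset F^p\qquad(k>\ell).
\]
Taking orthogonal complements, we obtain
\[
K_p\subset\bigoplus_\alpha\big(N^\alpha(0)\oplus\dots\oplus N^\alpha(\ell)\big).
\]
For $u\in U$, the restriction of $u_{(n)}$ to the right hand side is an orthogonal direct sum of copies of finitely many operators with finite-dimensional domains. It is therefore bounded.
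\end{proof}

\begin{theorem}\label{C2}
Let $V$ be a unitary VOA. Suppose that $\omega$ lies in the vertex subalgebra generated by a family of $C_2$-cofinite unitary subalgebras. Then $V$ is $C_2$-cofinite.
\end{theorem}

\begin{proof}
By Lemmas \ref{key} and \ref{tame}, $\omega$ is tame. Hence $L_0=\omega_{(1)}$ is bounded on $K_1$. Since $K_1$ is graded, it lies in a finite sum of weight spaces. Thus $V/C_2(V)\cong K_1$ is finite-dimensional.
\end{proof}

\section{Rationality of the generated VOA}

In the next three lemmas, $V$ is a unitary VOA which is $C_2$-cofinite and strongly local. By Proposition \ref{zhu} (1), $e^{-\beta L_0}$ is of trace class for all $\beta>0$. We use the notation of Section \ref{nets}, and we put $\tilde x=\theta x\theta$.

We recall the natural cone (\cite[Section 2.5.4]{BR}). Let $\mathcal N$ be a von Neumann algebra with a cyclic and separating vector $\Omega$, modular operator $\Delta$ and modular conjugation $J$. The sets $\{XJXJ\Omega\mid X\in\mathcal N\}$ and $\Delta^{1/4}\mathcal N_+\Omega$ have the same closure $\mathcal P$. This cone is preserved by each $XJXJ$. It is also self-dual: $\xi\in\mathcal P$ if and only if $(\eta|\xi)\ge0$ for all $\eta\in\mathcal P$.

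\begin{lemma}\label{cone}
For $x\in\M$ and $\beta>0$, we have $\Tr(x\tilde xe^{-\beta L_0})\ge0$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the modular operator of $(\M,\1)$. By (N2) and Borchers' theorem \cite{Bo}, $\Delta^{i\rho}P_\pm\Delta^{-i\rho}=e^{\mp2\pi\rho}P_\pm$ for real $\rho$. For $y\in\M$ and $s\ge0$, put $y_s=e^{\pm isP_\pm}ye^{\mp isP_\pm}\in\M$. Then
\[
\Delta^{i\rho}y_s\1=\exp(\pm ise^{\mp2\pi\rho}P_\pm)\,\Delta^{i\rho}y\1 .
\]
Both sides extend continuously to $-1/2\le\operatorname{Im}\rho\le0$, and holomorphically to the interior. At $\rho=-i/4$ we get
\begin{equation}\label{semi}
e^{-sP_\pm}\Delta^{1/4}y\1=\Delta^{1/4}y_s\1 .
\end{equation}

Let $\mathcal P_n$ be the natural cone of $\M\otimes M_n(\C)$ on $\mathcal H\otimes M_n(\C)$ for the vector $\1\otimes I_n$. Here $M_n(\C)$ has the Hilbert--Schmidt inner product, and the modular operator is $\Delta\otimes1$. The map $y\mapsto y_s$ preserves positivity of matrices over $\M$. By \eqref{semi}, $e^{-sP_\pm}\otimes1$ preserves $\mathcal P_n$. Since $P_++P_-=2L_0$ on the core $V$, the Trotter formula shows that $e^{-sL_0}\otimes1$ preserves $\mathcal P_n$.

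For $x_1,\dots,x_n\in\M$, the matrix $(x_i\tilde x_k\1)_{i,k}$ lies in $\mathcal P_n$: take for $X$ the matrix with first column $(x_i)$ and all other entries zero. Self-duality now gives
\begin{equation}\label{cp}
\sum_{i,k}(x_i\tilde x_k\1\,|\,e^{-sL_0}y_i\tilde y_k\1)\ge0\qquad(x_i,y_i\in\M,\ s\ge0).
\end{equation}

Next let $\mathcal Q$ be the natural cone of $\M\,\bar\otimes\,\M'$ on $\mathcal H\otimes\mathcal H$ for $\1\otimes\1$. Its modular conjugation is $J=\theta\otimes\theta$. Choose a homogeneous orthonormal basis $\mathcal B$ of $V$, and put
\[
\Xi=\sum_{b\in\mathcal B}e^{-\beta L_0/2}b\otimes\theta b .
\]
Then $(\xi\otimes\eta|\Xi)=(\xi|e^{-\beta L_0/2}\theta\eta)$. For $X=\sum_ix_i\otimes\tilde y_i$, the inner product of $XJXJ(\1\otimes\1)$ with $\Xi$ is therefore the sum \eqref{cp} with $s=\beta/2$. Such vectors are dense in $\mathcal Q$ by Kaplansky's theorem, so $\Xi\in\mathcal Q$.

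Since $x\tilde x\otimes1$ preserves $\mathcal Q$, we conclude that
\[
\Tr(x\tilde xe^{-\beta L_0})=(\Xi\,|\,(x\tilde x\otimes1)\Xi)\ge0.\qedhere
\]
\end{proof}

By Proposition \ref{zhu} (3), we may fix a module $G$ and a cyclic functional $t$ on $G$ with $SZ_V=Z_t$.

\begin{lemma}\label{dual}
For $u\in V$ and $\tau\in i\mathbb R_{>0}$, we have $\langle o(u)o(u^*)\rangle_{t,\tau}\ge0$.
\end{lemma}

\begin{proof}
Put $\sigma=-1/\tau=i\beta/2\pi$, so that $\beta>0$. Let
\[
v=\sigma^{L[0]}u,\qquad \Phi(z)=F_V(v,\theta v;z,\sigma).
\]
The function $\Phi$ is holomorphic on $0<\operatorname{Re}z<1$ and has period $\sigma$.

Let $f$ be smooth with support in $(0,1/2)$. Then $A=Y(v,f)$ is affiliated with $\M$. Apply Lemma \ref{cone} to $A_k=A\,1_{[0,k]}(|A|)\in\M$. For $\xi\in V$ we have $A_k\xi\to A\xi$ and $\|A_k\xi\|\le\|A\xi\|$, and the same holds for the adjoints. By the energy bounds, dominated convergence applies to the trace. Hence
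\begin{align*}
0\le\Tr\big(A\tilde Ae^{-\beta(L_0-c/24)}\big)
&=\sum_n\hat f_n\overline{\hat f_{-n}}\,\Tr\big(v_n(\theta v)_{-n}e^{-\beta(L_0-c/24)}\big)\\
&=\iint f(x)\overline{f(y)}\,\Phi(x+y)\,dx\,dy .
\end{align*}
For the last equality, insert the Fourier series of $\Phi(x+y-i\varepsilon)$ and let $\varepsilon\downarrow0$.

Thus $\Phi(x+y)$ is a positive semidefinite kernel on $(0,1/2)$. By the Bernstein--Widder theorem \cite[Chapter VI, \S21]{Wi}, there is a positive measure $\mu$ on $\mathbb R$ with $\Phi(z)=\int e^{sz}d\mu(s)$ for $0<z<1$. This formula extends to the strip $0<\operatorname{Re}z<1$. So the mean of $\Phi$ along any vertical line in the strip is $\mu(\{0\})\ge0$.

Since $\bar\sigma=-\sigma$, \eqref{star} gives $\theta v=\sigma^{L[0]}u^*$. Therefore
\[
Z_t(Y[u,z]u^*,\tau)=Z_V(\sigma^{L[0]}Y[u,z]u^*,\sigma)=Z_V(Y[v,\sigma z]\theta v,\sigma).
\]
By Proposition \ref{zhu} (2), $F_t(u,u^*;z,\tau)=\Phi(\sigma z)$. The constant Fourier coefficient of the left hand side is $\langle o(u)o(u^*)\rangle_{t,\tau}$. It is the mean along a horizontal line in $-\operatorname{Im}\tau<\operatorname{Im}z<0$. The map $z\mapsto\sigma z$ takes this line to a vertical line in $0<\operatorname{Re}z<1$, so the mean is nonnegative.
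\end{proof}

\begin{lemma}\label{nolog}
The function $SZ_V$ is a linear combination of $Z_{M^0},\dots,Z_{M^r}$.
\end{lemma}

\begin{proof}
For a module $W$, let $W^\dagger$ be the graded space of antilinear functionals on $W$, with $v_n$ acting as the transpose of $(v^*)_{-n}$. This is the contragredient of the complex conjugate module. Its weights are the complex conjugates of those of $W$. Replace $G$ by $G\oplus G^\dagger\oplus\bigoplus_jM^j$, and extend $t$ by zero. Then $G\cong G^\dagger$.

Fix $R\in\mathbb R$, and put
\[
G_{\le R}=\bigoplus_{\operatorname{Re}h\le R}G_{[h]},\qquad
\mathfrak A=\{o(v)|_{G_{\le R}}\mid v\in V\}.
\]
By associativity (\cite[Proposition 4.5.7]{LL}), every weight-preserving polynomial in the modes acts on $G_{\le R}$ as some $o(v)$. So $\mathfrak A$ is a finite-dimensional unital algebra.

Since $G\cong G^\dagger$, the rule $o(v)^*=o(v^*)$ is a well-defined antilinear anti-involution of $\mathfrak A$. The element $L_0\in\mathfrak A$ is central and fixed by $*$. The functional $T=\sum_{\operatorname{Re}h\le R}t_h$ on $\mathfrak A$ satisfies $T(ab)=T(ba)$.

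We first show that $T$ is positive. Let $a\in\mathfrak A$ and $0<q<1$. Let $u_q\in V$ be the image of $aq^{-L_0/2}$ under a fixed linear section of $o:V\to\mathfrak A$. The vectors $u_q$ lie in a fixed finite-dimensional space, and $\|u_q\|=O(q^{-R/2}|\log q|^k)$ for some $k$ as $q\to0$. The weights of $G$ outside $G_{\le R}$ have real part at least $R+\delta$ for some $\delta>0$. Lemma \ref{dual} and Proposition \ref{zhu} (1) give
\[
0\le\sum_ht_h\big(o(u_q)o(u_q^*)q^{L_0}\big)=T(aa^*)+O(q^\delta|\log q|^{k'})
\]
for some $k'$. Hence $T(aa^*)\ge0$.

By the Cauchy--Schwarz inequality, $\{a\mid T(aa^*)=0\}$ is a two-sided $*$-ideal on which $T$ vanishes. The quotient has a faithful $*$-representation on the Hilbert space defined by $T$, so it is semisimple. Therefore $T$ is a linear combination of characters of irreducible $\mathfrak A$-modules.

Let $h'-h\in\Z$. By the Jacobson density theorem, any family of linear maps $M^j_{[h]}\to M^j_{[h']}$ $(0\le j\le r)$ is induced by one polynomial in the modes which shifts weights by $h'-h$. Hence the nonzero spaces $M^j_{[h]}$ with $\operatorname{Re}h\le R$ are irreducible and pairwise inequivalent $\mathfrak A$-modules. They are the composition factors of the faithful module $G_{\le R}$, so there are no other irreducible modules. The projection of $G_{\le R}$ onto $G_{[h]}$ is a polynomial in $L_0$, and $R$ was arbitrary. Thus for every $h$ there are scalars $s_{j,h}$ with
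\[
t_h=\sum_js_{j,h}\Tr_{M^j_{[h]}} .
\]

Finally, suppose that $M^j_{[h]}$ and $M^j_{[h']}$ are both nonzero. By density, choose $x,y$ as in \eqref{cyc} such that $\Tr_{M^j_{[h]}}(yx)=1$ and $xM^i_{[h]}=0$ for $i\ne j$. Then
\[
s_{j,h}=t_h(yx)=t_{h'}(xy)=s_{j,h'}.
\]
Writing $s_j$ for this common value, we obtain $Z_t=\sum_js_jZ_{M^j}$.
\end{proof}

We can now combine the results above.

\begin{theorem}\label{main}
Let $V$ be a simple unitary VOA and $\{U^i\}_{i\in I}$ any family of strongly rational unitary subalgebras of $V$. Then the subalgebra generated by the $U^i$ is strongly rational.
\end{theorem}

\begin{proof}
This subalgebra $W$ is a unitary VOA, so it is simple, self-dual and of CFT type. The $U^i$ are unitary subalgebras of $W$. By Theorem \ref{C2} applied to $W$, it is $C_2$-cofinite. By Proposition \ref{local}, it is strongly local. Hence Lemma \ref{nolog} applies to $W$, and $W$ is rational by Proposition \ref{mcrae}.
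\end{proof}

Lemma \ref{ising} and Theorem \ref{main} give the following.

\begin{corollary}\label{cor}
Let $V$ be a simple unitary VOA and $E$ a set of Ising vectors in $V$. Assume that $V_1=0$ or that the elements of $E$ are real. Then $E$ generates a strongly rational VOA.
\end{corollary}

In particular, this VOA has rational central charge (\cite{DLM}), and its modules form a modular tensor category (\cite{Hu}). The moonshine VOA and the VOAs $V_L^+$ are unitary (\cite{DL}). So the corollary applies to every set of Ising vectors in the moonshine VOA, and to every set of the Ising vectors classified in \cite{Sh}.

\begin{corollary}\label{core}
Every simple unitary VOA $V$ has a strongly rational unitary subalgebra $V^{\rm rat}$ which contains all the others. The VOA $V$ is strongly rational if and only if $\omega\in V^{\rm rat}$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the family of all strongly rational unitary subalgebras. If $V$ is strongly rational, then $V=V^{\rm rat}$.

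Conversely, suppose $\omega\in V^{\rm rat}$. Then $V$ is $C_2$-cofinite by Theorem \ref{C2}. The irreducible $V^{\rm rat}$-modules are unitary by \cite[Theorem 1.1]{OA}, so all except the vacuum module have positive lowest weight. A simple conformal extension of such a strongly rational VOA is rational by \cite[Theorem 3.5]{HKL}.
\end{proof}

We end by showing that unitarity cannot be omitted.

\begin{example}\label{counter}
Let $\mathfrak g=\mathfrak{sl}_2$, $k=-4/3$ and $V=L_k(\mathfrak g)\otimes L_1(\mathfrak g)$. This VOA is simple, self-dual and of CFT type. It is not $C_2$-cofinite, because $k\notin\Z_{\ge0}$.

Let $\omega',\omega''$ be the conformal vectors of the two factors, and let $\{x_a\}$ be an orthonormal basis of $\mathfrak g$. The commutant of the diagonal affine subalgebra has conformal vector
\[
u=\frac1{k+3}\Big(\omega'+k\omega''-\sum_ax_a\otimes x_a\Big).
\]
Since $k$ is admissible, $u$ generates the strongly rational VOA $L(-22/5,0)$ (\cite{ACL}).

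Consider the conjugates of $u$ under $SL_2(\C)$ acting on the second factor. The adjoint representation is irreducible and nontrivial, so their span contains $\mathfrak g\otimes\mathfrak g$. Moreover,
\[
(x\otimes y)_{(2)}(x'\otimes y')=(y,y')\,[x,x']\otimes\1+k(x,x')\,\1\otimes[y,y'] ,
\]
and these vectors span $V_1$, which generates $V$. Hence $V$ is generated by copies of $L(-22/5,0)$ but is not $C_2$-cofinite.
\end{example}

\end{document}
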